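\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\ov}{\overline}

\newtheorem{dfn}{DEFINITION}
\newtheorem{theorem}{THEOREM}
\newtheorem{lem}{LEMMA}
\newtheorem{cor}{COROLLARY}
\newtheorem{prop}{PROPOSITION}
\newtheorem{rem}{REMARK}
\numberwithin{equation}{section}

\begin{document}
\title{The bottom of the multiplicative Markoff-Lagrange spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the bases $\alpha\in(1,\beta]$ for which some $\xi\ne0$ satisfies
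$\limsup\|\xi\alpha^n\|\le t$. Their Hausdorff dimension is at most
$2+\log 2t/\log\beta$, truncated to $[0,1]$, and equals this number when
$t>(\beta-1)^{-2}$. In particular it is zero for $t\le 1/(2\beta^2)$.
This is a Jarn\'ik type form of theorems of Pisot and Boyd. The proof rests on a counting
theorem for linear recurrences with a multiple transcendental root, which also gives the dimension
of the set of polynomials $A$ with $\limsup\|A(n)\alpha^n\|\le t$.
\end{abstract}

\section{Introduction}\label{section1}
Write $\|x\|$ for the distance from $x$ to $\Z$. The multiplicative Markoff-Lagrange spectrum of a
base $\alpha>1$ is
\[
\LL(\alpha)=\Bigl\{\limsup_{n\to\infty}\|\xi\alpha^n\|\ \Bigm|\ \xi\in\R\Bigr\}.
\]
For Pisot numbers, and more generally for recurrences with a monic hyperbolic characteristic
polynomial, the problem can be coded by a shift space. In this way Akiyama, Kamae and Kaneko
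\cite{AK,AKK} recovered many features of the classical spectrum. A general base has no such coding, and
it is not even known where its spectrum begins. Each step stretches an interval of $\xi$'s by $\alpha$,
and the condition $\|\xi\alpha^n\|\le t$ retains a proportion $2t$ of it. This suggests that the spectrum begins at
$1/(2\alpha)$. Some bases go much lower, and we ask how many. Put
\[
E(t)=\Bigl\{\alpha>1\ \Bigm|\ \limsup_{n\to\infty}\|\xi\alpha^n\|\le t\ \text{ for some }\xi\ne0\Bigr\}.
\]

Pisot \cite{Pis} proved that only countably many $\alpha\in E(t)$ satisfy $t<1/(2(\alpha+1)^2)$.
Boyd \cite{Boy} found uncountably many large $\alpha\in E(t)$ with $t$ of order $\alpha^{-2}$, by
allowing two roundings at each step. See \cite[Chapter 2]{Bug} for these results and \cite{Sch} for the gap between them.
The covering argument of Erd\H{o}s \cite{Erd} and Kahane \cite{Kah} bounds the dimension of such
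sets by the \emph{largest} number of roundings available at a step. The true dimension should be
governed by the \emph{average} number. The difficulty is to prove that sequences selected by an
exponentially rare condition still see this average.

We prove that they do. Our main result, Theorem \ref{thm:bases}, is the inequality
\begin{equation}\label{eq:main}
\dim_H\bigl(E(t)\cap(1,\beta]\bigr)\le
\min\Bigl\{1,\max\Bigl\{0,\,2+\frac{\log 2t}{\log\beta}\Bigr\}\Bigr\}
\qquad(0<t<\tfrac12,\ \beta>1),
\end{equation}
with equality whenever $t>(\beta-1)^{-2}$, the range in which two roundings are always possible. We
do not obtain equality for $1/(2\beta^2)<t\le(\beta-1)^{-2}$, and the theorem says nothing about an
individual base such as $3/2$.

A small change of the pair $(\xi,\alpha)$ changes $\xi\alpha^n$ by a sequence close to
$(a+bn)\alpha^n$. So the problem leads to recurrences with a multiple root, as in \cite{AKK}, but now
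the root is transcendental. Parseval's formula turns the counting of their integer approximations
into a question about self-affine measures whose linear part is a Jordan block. For a simple root
these measures are self-similar, and the required facts are due to Hochman \cite{Hoc}, Shmerkin
\cite{Shm}, and Jordan and Rapaport \cite{JR}. We prove the Jordan case here, following Hochman's scheme.
The use of a single translation to produce entropy is taken from Varj\'u \cite{Var} and
from \cite{OAI}, and the passage from one large fibre to a stationary measure goes back to
Furstenberg \cite{Fur}. These arguments give upper bounds. For the lower bound every term of the
sequence must obey the condition, and we need a further construction, given in Subsection \ref{sub:count}.

Here are two examples. By Pisot's theorem $E(t)\cap(1,10]$ is countable for $t<1/242$.
By Theorem \ref{thm:bases} it has dimension zero for $t\le1/200$, and
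\[
\dim_H\bigl(E(t)\cap(1,10]\bigr)=\log_{10}(200\,t)\qquad(1/81<t\le1/20).
\]
Next, following Mahler \cite{Mah}, call $\xi>0$ a $Z$-number in base $\alpha$ if all fractional parts of
$\xi\alpha^n$ are less than $1/2$. The bases $\alpha\le\sqrt2$ which have a $Z$-number form a set of
dimension zero, and those with $\alpha\le3/2$ form a set of dimension less than $0.291$.

\section{Basic notation}\label{section2}
Let $\alpha>1$, $d\ge1$ and $f(X)=(X-\alpha)^d=\sum_jA_jX^j$. Let $V$ be the space of sequences
$v_n=A(n)\alpha^n$, where $A\in\R[X]$ has degree less than $d$. We measure lengths and volumes in $V$
through the coordinates $v_0,\dots,v_{d-1}$. The shift has determinant $\alpha^d$ on $V$, and its inverse
has spectral radius $1/\alpha$. Hence, for fixed $\epsilon>0$,
\begin{equation}\label{eq:box}
\{v\in V\mid |v_j|\le\epsilon\ (0\le j<N)\}\ \text{ has volume}\gg\alpha^{-dN}\text{ and diameter}\ll N^d\alpha^{-N}.
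\end{equation}
The pairing $\langle\sum s_jX^j,v\rangle=\sum s_jv_j$ identifies $R=\R[X]/(f)$ with the dual of $V$.

As in the intertwining formula of \cite{AKK}, put
\[
(\A x)_n=\sum_{j=0}^dA_jx_{n+j},\qquad
(\B e)_n=\sum_{j\ge0}\rho_je_{n+j},\qquad
\rho_j=(-1)^d\binom{j+d-1}{d-1}\alpha^{-j-d}.
\]
The kernel of $\A$ is $V$. On bounded sequences $\B$ is the inverse of $\A$, and
$\sum|\rho_j|=(\alpha-1)^{-d}$. We apply $\B$ to a finite vector by extending it with zeros. Let
\[
\Gamma_N=\bigl\{((\A u)_n)_{0\le n<N}\mid u\in\Z^{N+d},\ u_0=\dots=u_{d-1}=0\bigr\}\subset\R^N .
\]
This lattice has a triangular basis with ones on the diagonal, so $[0,1)^N$ is a fundamental domain.
Forgetting the last $b$ coordinates maps $\Gamma_{N+b}$ onto $\Gamma_N$ with kernel $\{0\}\times\Gamma_b$.
For a function $F$ on $\R^N$ we write $\ov F=\sum_{g\in\Gamma_N}F(\cdot+g)$.
When a block length $b$ is given, $x^{(i)}$ stands for $(x_{ib},\dots,x_{ib+b-1})$.

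\begin{dfn}
(1) The number $\alpha$ is \emph{separated} if for every $H$ there is $C$ such that
$|s(\alpha)|\ge e^{-Cn}$ for all $n\geq1$ and all nonzero $s\in\Z[X]$ of degree less than $n$ and height at most $H$.\\
(2) A bounded set $\K\subset\R^b$ is \emph{$t$-admissible} if $|(\B e)_j|\le t$ for all $j\ge0$
whenever all blocks $e^{(i)}$, $i\ge0$, lie in $\K\cup\{0\}$.
\end{dfn}

\begin{lem}\label{lem:sep}
The numbers $\alpha>1$ which are not separated form a set of Hausdorff dimension zero.
\end{lem}
\begin{proof}
This is standard; compare \cite{Hoc}. Fix $H$ and $\alpha_0>1$. If $s\neq0$ has height at most $H$, then
$g(z)=z^{\deg s}s(1/z)$ satisfies $|g(0)|\ge1$ and $|g(z)|\le H/(1-|z|)$. By Jensen's formula, $g$ has at most
$r=r(H,\alpha_0)$ zeros in $|z|\le(1+\alpha_0^{-1})/2$. Divide them out and apply Harnack's inequality. We find that
$\{\alpha\ge\alpha_0\mid|s(\alpha)|<e^{-Cn}\}$ is covered by $r$ intervals of length $O(e^{-Cn/r})$.
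There are $(2H+1)^n$ polynomials of degree less than $n$. A transcendental $\alpha\ge\alpha_0$ for which the
condition fails for $H$ lies, for every $C$, in one of these sets for infinitely many $n$. Such $\alpha$ form a
set of dimension at most $r\log(2H+1)/C$, and $C$ is arbitrary.
\end{proof}

We write $\T=\R/\Z$, and use $H$, $I$ and $D(\cdot\|\cdot)$ for entropy, mutual information and relative entropy.
We often use Gibbs' inequality
$\E_P\log\Psi\le D(P\|Q)+\log\int\Psi\,dQ$, in which equality holds if $dP$ is proportional to $\Psi\,dQ$.

\section{A counting theorem for linear recurrences}\label{section3}
Throughout this section $\alpha$ is separated. Let $\tau$ be a centred nondegenerate Gaussian vector in $V$.
Our first tool says that $\tau$ modulo one behaves at most like a sequence of independent uniform
variables, apart from the contribution of a single orbit.

\begin{theorem}\label{thm:U}
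Let $F_1,\dots,F_L\colon\T^b\to[0,\infty)$ be continuous, and let
$M>0$ be at least $\int F_l$ and $\alpha^{-db}\sup F_l$ for every $l$. Then
\[
\E\prod_{i=0}^{n-1}F_{l_i}\bigl((y+\tau)^{(i)}\bigr)\le M^ne^{o(n)},
\]
uniformly in $y\in\T^{nb}$ and in $l_0,\dots,l_{n-1}$.
\end{theorem}

The applications use the following consequence.

\begin{theorem}\label{thm:count}
Let $0<t<1/2$.\\
(1) Let $\kappa>\max\{1,2t\alpha^d\}$ and let $N$ be large. Every translate of $\Z^{N+d}$ contains at
most $\kappa^N$ vectors $u$ for which some $v\in V$ with $|v_0|,\dots,|v_{d-1}|\le1$ satisfies
$|u_j-v_j|\le t$ for $0\le j<N+d$.\\
(2) Let $t>(\alpha-1)^{-d}$ and $0<\kappa<2t\alpha^d$. There are $N$ and a $t$-admissible set
$\K\subset\R^N$ which meets every coset of $\Gamma_N$ in at least $\kappa^N$ points.
\end{theorem}

\subsection{Entropy of the frequencies}
Fix $B\ge1$ and a finite set $\D$ of integer polynomials of degree less than $B$, viewed as a subset of $R$.
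Let $T$ be multiplication by $X^B$ on $R$, and $\lambda=\log\det T=dB\log\alpha$. Give $R$ a
Euclidean norm with $\|T^{-1}\|<1$. Consider a stationary process $(s_j)_{j\in\Z}$ with values in $\D$, with shift
$\sigma$ and entropy $h$. Let $\PP_a$ be the $\sigma$-algebra generated by $(s_j)_{j\le a}$, write
$s_{(a,m]}=(s_{a+1},\dots,s_m)$, and put
\[
S_a=\sum_{j>a}T^{-j}s_j,\qquad \delta=H(s_1\mid S_0,\PP_0).
\]

\begin{prop}\label{prop:erg}
If the process is ergodic and $\delta>0$, then $\delta=h-\lambda$.
\end{prop}

Let $g_i$ $(i\in\Z)$ be standard Gaussian vectors in $R$, independent of each other and of everything else. Put
$G_a=\sum_{i>a}T^{-i}g_i$, and let $\gamma$ be the law of $G_0$. For a bounded random vector $Y$ and $a\le m$, put
\[
H_{a,m}(Y)=I(Y;Y+G_m)-I(Y;Y+G_a).
\]
This depends only on the law of $Y$. As usual, $H_{a,m}(Y\mid Z)$ is the mean of its values on the conditional laws.
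The vector $G_a$ is $G_m$ plus independent noise, and $T^aG_a$ has law $\gamma$. This gives the following
familiar properties.
\begin{enumerate}
\item[(H1)] $0\le H_{a,m}\le(m-a)\lambda$. It is invariant under translations, and
$H_{a,m}(T^{-j}Y)=H_{a-j,m-j}(Y)$.
\item[(H2)] $H_{a,m}(Y)-H_{a,m}(Y\mid Z)=I(Z;Y+G_m\mid Y+G_a)\ge0$.
\item[(H3)] $I(Y;Y+G_m)=H(\lfloor T^mY\rfloor)+O(1)$, with integer parts taken in a fixed basis.
A bounded change of $T^mY$ changes both sides by $O(1)$.
\item[(H4)] For a fixed nondegenerate Gaussian $G$ and any linear map $L$, we have
$I(Y;LY+G)\ll\|L\|^2\,\E|Y-\E Y|^2$.
\end{enumerate}
Write $X=\alpha e^{\mathcal N}$ with $\mathcal N\in R$ nilpotent. In (H3) we use the basis
$\mathcal N^{d-1},\dots,\mathcal N,1$.

\begin{proof}[Proof of Proposition \ref{prop:erg}]
\emph{Step 1: reduction.}
Put $\Delta_m=H_{m,m+1}(S_0\mid\PP_0)$. By stationarity $H_{m,m+1}(S_0\mid\PP_1)=\Delta_{m-1}$, so (H2) gives
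\[
\Delta_m-\Delta_{m-1}=I(s_1;S_0+G_{m+1}\mid S_0+G_m,\PP_0)\ge0 .
\]
Summing over $m\in\Z$, we see that $\Delta_m$ increases to
$\Delta=I(s_1;S_0\mid\PP_0)=h-\delta$. We have $\Delta\le\lambda$ and must prove equality.
Suppose that $\Delta<\lambda$, and, if $d>1$, that the proposition holds for $d-1$.

Let $W=\R\mathcal N^{d-1}$, and use primes for objects attached to $R/W$, which is the ring belonging to $d-1$.
Passing to the quotient can only increase $\delta$. Hence $\Delta'=\lambda'=\lambda-\lambda/d$. Let $\psi_K$ be
$K\lambda'$ minus the entropy of the conditional law of $\lfloor (T^KS_0)'\rfloor$ given $\PP_0$.
Then $\psi_K\ge-O(1)$ and, by (H3), $\E\psi_K=o(K)$. For $d=1$ we have $\psi_K=0$.

\emph{Step 2: the law of the tail is not translation invariant.}
For a measure $\mu$ on $R$, let $\omega(\mu,v)$ be the total variation distance between $\mu*\gamma$ and its
translate by $v$. Let $\mu_m$ be the conditional law of $S_{-m}$ given $\PP_{-m}$. We claim that for every $c\in(0,1)$
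there is $\eta>0$ such that, for all large $m$,
\begin{equation}\label{eq:noninv}
\Prob\bigl(\omega(\mu_m,v)>\eta\ \text{ whenever }c\le|v|\le1/c\bigr)\ge1-c/2 .
\end{equation}

Put $\epsilon=(\lambda-\Delta)/3$. Let $\varphi_k$ be the value of $H_{k,k+1}$ at the conditional law of $S_0$
given $\PP_0$, so that $\E\varphi_k=\Delta_k$. For $m\ge a+k$, (H2) gives
\[
H_{-a,K-a}(\mu_m)\ge\E\Bigl[\,\sum_{i=-a}^{K-a-1}\varphi_k\circ\sigma^{i-k}\Bigm|\PP_{-m}\Bigr],
\]
while the left side has mean at most $K\Delta$. Take $k$ large and then $K$ large. By the mean ergodic theorem,
$H_{-a,K-a}(\mu_m)/K$ is then as close to $\Delta$ in $L^1$ as we wish, uniformly in $a$ and $m$.
Also $\E|\psi_K|=o(K)$. So we can fix $k$ and an arbitrarily large $K$ such that, for each $a$ and each $m\ge a+k$,
\begin{equation}\label{eq:good}
H_{-a,K-a}(\mu_m)\le(\Delta+\epsilon)K,\qquad \E[\psi_K\circ\sigma^{-a}\mid\PP_{-m}]\le\epsilon K
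\end{equation}
hold with probability at least $1-c/(2d)$.

For $v\ne0$ the coordinates of $e^{x\mathcal N}v$ are $P(x)$ and its successive derivatives, where $P$ is a nonzero
polynomial of degree less than $d$. Far from the roots of $P$, the first coordinate dominates the others.
Choose $a_1,\dots,a_d\ge K$ large and far apart. Then for every $v$ with $c\le|v|\le1/c$ there is
$a\in\{a_1,\dots,a_d\}$ for which $T^{-a}v$ is as short, and as nearly parallel to $W$, as we wish.
Let $U$ be uniform on $\{v,2v,\dots,qv\}$, where $q=\lceil|T^{-a}v|^{-1}\rceil$. For suitable $a_i$, the variable
$T^{-a}U$ can be coupled to within $\|T^K\|^{-1}$ of a variable $U_0$ uniform on a unit segment of $W$.
Given $\PP_{-a}$, the vector $\lfloor T^K(T^{-a}S_{-a}+U_0)\rfloor$ has entropy at least
\[
(K\lambda'-\psi_K\circ\sigma^{-a})+K\lambda/d-O(1),
\]
the first term coming from its last $d-1$ coordinates and the second from its first coordinate.
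As $T^{-a}(S_{-a}+U)$ is bounded, (H1)--(H3) yield
\[
H_{-a,K-a}(\mu_m*U)\ge K\lambda-\E[\psi_K\circ\sigma^{-a}\mid\PP_{-m}]-O(1).
\]
Let $Y$ have law $\mu_m$ and be independent of $U$. Since $a\ge K$, (H2) shows that the left side exceeds
$H_{-a,K-a}(\mu_m)$ by at most $I(U;Y+U+G_0)$. The number $q$ is bounded. So this information is at most $1$ if
$\omega(\mu_m,v)\le\eta$ and $\eta$ is small. Under \eqref{eq:good} we would then get
$(\Delta+\epsilon)K\ge(\lambda-\epsilon)K-O(1)$, which is false for large $K$. Taking the $d$ values of $a$ together
proves \eqref{eq:noninv}.

\emph{Step 3: a word which is resolved only at a later scale.}
Let $n$ be large and $\theta=\sum_{j=1}^nT^{-j}s_j$. Since $\alpha$ is separated, there is a constant $C$ such that
$\lfloor T^N\theta\rfloor$ determines $s_{(0,n]}$ for $N=Cn$. By (H3),
$I(\theta;\theta+G_N\mid\PP_0)\ge hn-O(1)$. On the other hand
$I(\theta;\theta+G_n\mid\PP_0)\le\Delta n+O(1)$, because $T^n(S_0-\theta)$ is bounded. Moreover
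\[
I(\theta;s_{(n,N]}\mid\PP_0)\le H(s_{(n,N]})-(N-n)h=o(n).
\]
Hence $H_{n,N}(\theta\mid\PP_0,s_{(n,N]})\ge\delta n-o(n)$ by (H2). Each scale contributes at most $\lambda$. So there is
$j<N$ with
\[
j-n\ge\delta n/(3\lambda),\qquad H_{j,j+1}(\theta\mid\PP_0,s_{(n,N]})\ge\delta/(2C).
\]

Let $m$ be fixed and $n$ large in terms of $m$. Let $(\tilde G_a)$ be an independent copy of $(G_a)$, and let $\G$ be generated by
$\PP_0$, $s_{(n,j-m]}$ and $\theta+\tilde G_j$. Let $\tilde\theta$ be a copy of $\theta$ which is conditionally independent of it given $\G$,
and put $v=T^j(\theta-\tilde\theta)$. By (H2),
$I(\theta;\theta+\tilde G_{j+1}\mid\G)\ge\delta/(2C)$. Given $\G$ and $\theta$, the vector $T^j(\theta+\tilde G_{j+1})$ is Gaussian, with a fixed
covariance and a mean which is affine in $T^j\theta$. So (H4) gives $\E|v|^2\gg1$. Also $v$ is the difference of
$T^j(\theta+\tilde G_j-\tilde\theta)$ and $T^j\tilde G_j$, each of law $\gamma$, so $\E|v|^4\ll1$. Therefore there is $c>0$,
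independent of $m$ and $n$, with
\begin{equation}\label{eq:spread}
\Prob(c\le|v|\le1/c)\ge c .
\end{equation}

\emph{Step 4: contradiction.}
Put $Y_i=S_0+G_i$ and $s_*=s_{(j-m,j+m]}$. Since $j-n\to\infty$,
\[
\iota:=I(\theta;s_*\mid\G)\le H(s_*\mid s_{(n,j-m]})-2mh\longrightarrow0\qquad(n\to\infty).
\]
Fix $r<m$. Given $\G$ and $s_*$, the vector $T^jS_0$ is known up to an error of bounded second moment. By (H4),
$I(\theta;Y_{j-r}\mid\G)\le\iota+O(\|T^{-r}\|^2)$. The chain rule and (H2) give
\begin{align*}
I(\theta;Y_j\mid Y_{j-r},\G)&\le I(s_{(0,j-m]};Y_j\mid Y_{j-r},\PP_0)\\
&=\sum_{i=j-r}^{j-1}(\Delta_i-\Delta_{i-j+m})\le r(\Delta-\Delta_{m-r}).
\end{align*}
Taking $r$, $m$, $n$ large in this order thus makes $I(\theta;Y_j\mid\G)$ arbitrarily small.

Let $\mu_\theta$ be the conditional law of $T^jS_{j-m}$ given $\G$ and $\theta$, that is, given $\PP_{j-m}$.
It is distributed like $\mu_m$. The conditional law of $T^jY_j$ is the translate of $\mu_\theta*\gamma$ by $T^j\theta$
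and by a $\G$-measurable vector. By Pinsker's inequality, the translate of $\mu_\theta*\gamma$ by $v$ is therefore
arbitrarily close to $\mu_{\tilde\theta}*\gamma$ in mean total variation. Again by Pinsker's inequality, the mean distance between
$\mu_\theta*\gamma$ and $\mu_{\tilde\theta}*\gamma$ is $O(\sqrt\iota+\|T^{-m}\|)$. So $\E\,\omega(\mu_\theta,v)$ is
arbitrarily small. But \eqref{eq:noninv} and \eqref{eq:spread} give $\E\,\omega(\mu_\theta,v)\ge\eta c/2$.
\end{proof}

\begin{prop}\label{prop:fibre}
Let $w\colon\D\to(0,\infty)$. Uniformly in $\zeta\in R$,
\[
\sum\prod_{j=1}^nw(s_j)\le\max\Bigl\{\max_\D w,\ e^{-\lambda}\sum_\D w\Bigr\}^ne^{o(n)},
\]
where the sum is over the words in $\D^n$ with $|\zeta-\sum_jT^{n-j}s_j|\le1$.
\end{prop}
\begin{proof}
Take a sequence of lengths $n$ and points $\zeta$ along which the sum $\Sigma_n$ has the largest growth rate. Choose a word in the sum
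with probability proportional to its weight. Then
\[
\log\Sigma_n=\sum_jH(s_j\mid s_{(0,j-1]})+\sum_j\E\log w(s_j).
\]
Extend the word on both sides by a fixed letter, and average its law over the shifts by $0,\dots,n-1$.
Along a subsequence these averages converge to a stationary law $\nu$.
Given $s_{(0,j-1]}$, the vector $T^nS_{j-1}$ is known up to $O(1)$. Hence, for fixed $m<j$, (H4) gives
\[
H(s_j\mid s_{(0,j-1]})\le H(s_j\mid s_{(j-1-m,j-1]},\,S_{j-1}+G_{j+m})+o(1)\qquad(n-j\to\infty).
\]
The entropy on the right is a concave and weakly continuous function of the law of the shifted process. Its value at $\nu$
decreases to $\delta(\nu)$ as $m\to\infty$. Thus
\[
\lim\tfrac1n\log\Sigma_n\le\delta(\nu)+\E_\nu\log w(s_1).
\]
Invariant events are $\PP_0$-measurable up to null sets, so the right side is the average of its values on the ergodic
components. On a component with $\delta=0$ it is at most $\log\max w$. On any other component it equals
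$h-\lambda+\E\log w(s_1)\le\log\sum w-\lambda$, by Proposition \ref{prop:erg}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:U}}
Put $\Lambda=db\log\alpha$. Let $(x^{(i)},l_i)_{i\in\Z}$ be a stationary process in $\T^b\times\{1,\dots,L\}$.
Let $z$ be obtained from $x$ by adding to the coordinates independent Gaussians of a fixed small variance, modulo one.
Let $p_n(z\mid l)$ be the density of $z^{(0)},\dots,z^{(n-1)}$ given $l_0,\dots,l_{n-1}$. It is continuous, and lies between $C^{-n}$
and $C^n$. By the Shannon--McMillan--Breiman theorem for densities \cite{Bar}, applied to $(z,l)$ and to $l$, the variable
$\frac1n\log p_n(z\mid l)$ converges in $L^1$ to a bounded invariant random variable $a$. Since the noise is independent and
identically distributed, every invariant event is determined by $(x,l)$. Conditioning on such an event gives a process of the same
kind and does not change $a$ on the event. Put
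\[
J_n=I\bigl(\tau;(z+\tau)^{(0)},\dots,(z+\tau)^{(n-1)}\bigm|l_0,\dots,l_{n-1}\bigr),
\]
with $\tau$ independent of $(z,l)$.

\begin{lem}\label{lem:cap}
We have $\limsup_{n\to\infty}J_n/n\ge\E\min\{a,\Lambda\}$.
\end{lem}
\begin{proof}
Split the space into finitely many invariant events, on each of which $a$ lies in an interval $[a_0,a_0+\epsilon]$.
Revealing the event increases $J_n$ by $O(1)$. So it is enough to assume $a_0\le a\le a_0+\epsilon$ and to show that, for all large $m$,
\begin{equation}\label{eq:cap}
\liminf_{n\to\infty}\frac{J_{nm}}{nm}\ge\min\{a_0,\Lambda\}-7\epsilon .
\end{equation}

Let $q$ be the law of $(l_0,\dots,l_{m-1})$. For each word $l$ with $q_l>0$, choose a trigonometric polynomial $\Phi_l$
on $\T^{mb}$ within a factor $2$ of $\min\{p_m(\cdot\mid l),e^{(a_0+2\epsilon)m}\}$. For large $m$,
\[
\E\log\Phi_l(z)\ge(a_0-\epsilon)m,\qquad \int\Phi_l\le2,\qquad\int\Phi_l^2\le4e^{(a_0+2\epsilon)m}.
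\]
Let $\Phi(z,l)$ be the product of these functions over $n$ consecutive groups of $m$ blocks, and put
$Z(y,l)=\E_\tau\Phi(y+\tau,l)$. Let $Q$ be the product of Haar measure and $q^{\otimes n}$.
Identify frequencies on $\T^{mb}$ with integer polynomials of degree less than $B=mb$, and put
$w(s)=\sum_lq_l|\widehat\Phi_l(s)|^2$. By Parseval's formula,
\[
\int Z^2\,dQ=\sum_{s_1,\dots,s_n}\ \prod_{j}w(s_j)\,\bigl|\E\,e^{2\pi i\langle\sum_jX^{(n-j)B}s_j,\,\tau\rangle}\bigr|^2 .
\]
The last factor is a Gaussian function of $\sum_jT^{n-j}s_j\in R$. Covering $R$ by unit balls and using Proposition
\ref{prop:fibre}, we get
\[
\log\int Z^2\,dQ\le n\log4+nm\max\{0,a_0+2\epsilon-\Lambda\}+o(n).
\]

Now let $y=z-\tau$ on the first $nm$ blocks. As $\tau$ is symmetric, $J:=J_{nm}=I(\tau;y\mid l)$. Apply Gibbs' inequality to the law of $\tau$ given $(y,l)$, and
then to the law $P$ of $(y,l)$:
\[
\E\log\Phi(z,l)\le J+\E\log Z(y,l),\qquad 2\,\E\log Z(y,l)\le D(P\|Q)+\log\int Z^2\,dQ .
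\]
For large $m$ we also have
\begin{align*}
D(P\|Q)&=\E\log p_{nm}(z\mid l)-J+nH(q)-H(l_0,\dots,l_{nm-1})\\
&\le(a_0+2\epsilon)nm-J+o(n).
\end{align*}
Combining these bounds gives $J\ge nm(\min\{a_0,\Lambda\}-6\epsilon)-n\log4-o(n)$, which proves \eqref{eq:cap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:U}]
After adding a small constant we may assume that $F_l>0$. Take a sequence of $n$, $y$, $l$ along which the expectation $Z_n$ in the theorem
has the largest growth rate. Let $\tau^*$ have the law of $\tau$ weighted by the product, and put $x=y+\tau^*$. Then
\begin{equation}\label{eq:gibbs}
\log Z_n=\sum_{i<n}\E\log F_{l_i}(x^{(i)})-D_n,\qquad D_n=D(\tau^*\|\tau).
\end{equation}
Extend $y$ and $l$ arbitrarily, and average the law of $(x^{(i)},l_i)_i$ over the shifts by $0,\dots,n-1$ blocks.
Along a subsequence we obtain a stationary limit $\nu$. Add noise to $x$ as above to get $z$.

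We bound $D_n$ from below. Fix $m$, and choose in $[0,n)$ consecutive disjoint segments of $m$ blocks. Let $\tau_1,\tau_2,\dots$ be
independent copies of $\tau$, independent of $z$, with $\tau_j$ shifted so that its time $0$ is the beginning of the $j$-th segment.
Their sum $\tilde\tau$ has bounded covariance in $V$. Comparing differential entropies with that of a Gaussian gives
\[
I(\tilde\tau;z+\tilde\tau)\le I(\tilde\tau;\tau^*+\tilde\tau)\le D_n+O(1).
\]
Let $\tau_{>j}=\sum_{i>j}\tau_i$, and let $O_j$ be the restriction of $z+\tau_j+\tau_{>j}$ to the $j$-th segment. By the chain rule, the left side is at least
\[
\sum_jI(\tau_j;O_j)\ge\sum_j\bigl(I(\tau_j;O_j\mid\tau_{>j})-I(\tau_{>j};O_j\mid\tau_j)\bigr).
\]
The first term in the bracket is $J_m$ evaluated at the law of the $j$-th segment. The second is at most a constant $C'$
independent of $m$. Indeed, $z$ contains Gaussian noise, and the squares of the coordinates of $\tau_{>j}$ on the segment have bounded total mean.
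The quantity $J_m$ is a convex and weakly continuous function of the law of $(x,l)$. Averaging over the $m$ possible
positions of the segments, we get $\liminf D_n/n\ge(J_m(\nu)-C')/m$. By Lemma \ref{lem:cap},
\[
\liminf D_n/n\ge\E_\nu\min\{a,\Lambda\}.
\]

If the variance of the noise is small, \eqref{eq:gibbs} now gives
\[
\lim\tfrac1n\log Z_n\le\epsilon+\E_\nu\bigl[\log F_{l_0}(z^{(0)})-\min\{a,\Lambda\}\bigr].
\]
On the event $a>\Lambda$, the bracket is at most $\log M$. On the invariant event $a\le\Lambda$, apply Gibbs' inequality to the conditioned
process and to $\prod_{i<m}F_{l_i}$, with the $l_i$ given, and let $m\to\infty$. It shows that the conditional mean of
$\log F_{l_0}(z^{(0)})-a$ is at most $\log M$. As $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}\label{sub:count}
\begin{proof}[Proof of the first statement]
Choose $t<t'<1/2$ and a continuous $F\colon\T\to[0,1]$ which equals $1$ on $[-t',t']$ and satisfies $\alpha^d\int F<\kappa$.
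Let the translate be $y+\Z^{N+d}$. By \eqref{eq:box}, each $u$ to be counted gives a set of $v\in V$ of volume $\gg\alpha^{-dN}$ on which
$|u_j-v_j|\le t'$ for all $j<N+d$. These sets are disjoint and lie in a fixed bounded set. So the number of $u$ is
$\ll\alpha^{dN}\E\prod_jF(\tau_j-y_j)$, and Theorem \ref{thm:U} applies with $b=1$.
\end{proof}

For the second statement we transfer Theorem \ref{thm:U} to the lattices $\Gamma_N$.

\begin{lem}\label{lem:lattice}
Let $t<1/2$ and $b\ge d$. Let $F_1,\dots,F_L\ge0$ be continuous functions supported in a $t$-admissible subset of $\R^b$, with
$\int F_l\le M$ and $\sup F_l\le M$. Then, uniformly in $c$ and in the $l_i$,
\[
\sum_{e\in c+\Gamma_{nb}}\ \prod_{i<n}F_{l_i}(e^{(i)})\le M^ne^{o(n)} .
\]
\end{lem}
\begin{proof}
Put $N=nb$, and write $c=\A y$ with $y_0=\dots=y_{d-1}=0$. Fix $t<t'<1/2$, and let $[\,\cdot\,]$ denote the representative in $[-1/2,1/2)$,
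taken in each coordinate. Suppose that $e$ contributes to the sum. Then $|\B e|\le t$, and
$\B e=[y+v]$ on $0\le j<N+d$ for some bounded $v\in V$. By \eqref{eq:box}, there is a set of $v$ of volume $\gg\alpha^{-dN}$ on which
$\|y_j+v_j\|\le t'$ for these $j$ and $\A[y+v]=e$. Different $e$ give disjoint sets.
Let $\chi\colon\T\to[0,1]$ be continuous, equal to $1$ on $[-t',t']$ and to $0$ near $1/2$. The sum is then
\[
\ll\alpha^{dN}\,\E\prod_{j<N}\chi(y_j+\tau_j)\prod_{i<n}F_{l_i}\bigl((\A[y+\tau])^{(i)}\bigr).
\]
Group the blocks $m$ at a time, and replace the last factor $F_{l_i}$ of each group by $M$. Each group becomes a continuous function on $\T^{mb}$
of its own coordinates, bounded by $M^m$. Its integral is at most $\alpha^{-d(m-1)b}M^m$, by the triangular change of variables $e=\A x$ in the first
$(m-1)b$ coordinates. Theorem \ref{thm:U} bounds the sum by $M^n\alpha^{dbn/m}e^{o(n)}$, and $m$ is arbitrary.
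\end{proof}

\begin{proof}[Proof of the second statement]
Choose $t_1$ with $(\alpha-1)^{-d}<t_1<t$, and $\kappa_1$ with $\max\{1,\kappa\}<\kappa_1<2t_1\alpha^d$. Let $\epsilon>0$ be small.

\emph{Step 1: two weights.}
Choose $j_0$ with $\sum_{j\ge j_0}|\rho_j|\le\epsilon/2$. For large $b$ put $\K_0=[-1-\epsilon,1+\epsilon]^b$. Let $\K_1$ be the set of $e\in\R^b$ with
\[
|(\B e)_j|\le t_1\quad(0\le j<b),\qquad |(\B e)_j|\le\epsilon\quad(0\le j<d\ \text{ or }\ b-j_0\le j<b).
\]
The union $\K_0\cup\K_1$ is $(t_1+O(\epsilon))$-admissible, the constant depending only on $\alpha$ and $d$. To see this, split a concatenation
into its blocks of the two kinds. The blocks from $\K_0$ contribute at most $t_1+O(\epsilon)$ to any coordinate of $\B e$. They contribute at most $\epsilon$ within a block
from $\K_1$, except at its last $j_0$ places, where the contribution of that block itself is at most $\epsilon$. A block from $\K_1$ contributes nothing after its end.
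Before its beginning it contributes an exponentially decaying sequence of size $O(\epsilon)$.

Let $\chi_0\le1/2$ be a continuous nonnegative function supported in $[-1-\epsilon,1+\epsilon]$, with $\sum_{k\in\Z}\chi_0(\cdot+k)=1$.
Put $F_0(e)=\prod_{j<b}\chi_0(e_j)$. Since $\Gamma_b$ is triangular, $\ov{F_0}=1$. The volume of $\K_1$ is $\gg_\epsilon(2t_1\alpha^d)^b$.
So for large $b$ there is a continuous probability density $F_1\le\kappa_1^{-b}$ supported in $\K_1$. Fix such a $b$.

\emph{Step 2: most cosets contain many points.}
Put
\[
\eta=\frac{\epsilon/3}{1+\sup\ov{F_1}},\qquad F_*=\eta F_1+(1-\eta)F_0 .
\]
For $c\in[0,1)^{nb}$ we define weights $\Phi_i\in\{F_1,F_*\}$ inductively, with $\Phi_i$ depending only on the first $i$ blocks of $c$, and put
\[
Z_n(c)=\sum_{e\in c+\Gamma_{nb}}\ \prod_{i<n}\Phi_i(e^{(i)}),\qquad Z_0=1 .
\]
If we took $\Phi_i=F_1$, the ratio $Z_{i+1}/Z_i$, as a function of $c^{(i)}$, would be a convex combination $r$ of translates of $\ov{F_1}$.
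We do take $\Phi_i=F_1$ if $\sup|r-1|\le\epsilon/3$. Otherwise we call the step \emph{exceptional} and take $\Phi_i=F_*$, for which the ratio is
$1+\eta(r-1)$.

In both cases the ratio has mean one in $c^{(i)}$ and is within $\epsilon/3$ of $1$. Thus $Z_n$ is a probability density on the cube, and
$Z_n\ge(1-\epsilon)^n$. At an exceptional step the ratio $r_*$ differs from $1$ by at least $\eta\epsilon/3$ somewhere. The possible ratios are equicontinuous,
so $\int r_*\log r_*\ge c_0$ for a constant $c_0>0$. By Lemma \ref{lem:lattice} with $M=1$,
\[
c_0\int\#\{\text{exceptional steps}\}\,Z_n\,dc\le\int Z_n\log Z_n\,dc\le o(n).
\]
Hence, with probability $1-o(1)$ for the density $Z_n$, at most $\epsilon n$ steps are exceptional. Each term of $Z_n(c)$ is then at most
$\kappa_1^{-(1-\epsilon)nb}$. So $c+\Gamma_{nb}$ has at least
\[
M_n=(1-\epsilon)^n\kappa_1^{(1-\epsilon)nb}
\]
points in $(\K_0\cup\K_1)^n$.

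For the density $Z_n$, the conditional density of each coordinate given the preceding ones is within $\epsilon$ of $1$.
Replace each coordinate by the value of its conditional distribution function. This moves it by at most $\epsilon$, and turns $Z_n\,dc$ into Lebesgue measure.
Let $\K'$ and $\K''$ be the closed neighbourhoods of $(\K_0\cup\K_1)^n$ of radii $\epsilon$ and $2\epsilon$ in the maximum norm. We conclude that, outside a set of
$c$ of \emph{Lebesgue} measure $o(1)$, the coset $c+\Gamma_{nb}$ has at least $M_n$ points in $\K'$. For small $\epsilon$, the set $\K''$ is $t$-admissible and $M_n\geq1$.

\emph{Step 3: all cosets contain many points.}
Now take $B=nb$ as the block length. Let $\varphi\colon\R^B\to[0,1]$ be continuous, equal to $1$ on $\K'$, and supported in $\K''$. Put
\[
\Psi_1=\frac{\varphi}{\max\{\ov\varphi,M_n\}},\qquad
\Psi_0(e)=\bigl(1-\ov{\Psi_1}(e)\bigr)\prod_{j<B}\chi_0(e_j).
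\]
Then $\ov{\Psi_0}+\ov{\Psi_1}=1$, $\Psi_1\le1/M_n$ and $\Psi_0\le2^{-B}$. By Step 2, $\int\Psi_0=o(1)$ as $n\to\infty$.
Fix $n$ so large that $\Psi_1+3^{1/\epsilon}\Psi_0$ has integral and supremum at most $2$. Summing over the blocks from the last to the first, we have for every $c$
\[
\sum_{l\in\{0,1\}^m}\ \sum_{e\in c+\Gamma_{mB}}\ \prod_{i<m}\Psi_{l_i}(e^{(i)})=1 .
\]
By Lemma \ref{lem:lattice} applied to $\Psi_1+3^{1/\epsilon}\Psi_0$, the terms in which $l$ has at least $\epsilon m$ zeros contribute at most
$(2/3)^me^{o(m)}$. This is less than $1/2$ for large $m$. Every other term is at most $M_n^{-(1-\epsilon)m}$. Hence $c+\Gamma_{mB}$ has at least
$2^{-m-1}M_n^{(1-\epsilon)m}$ points in $(\K'')^m$. For small $\epsilon$ and large $n$ this exceeds $\kappa^{mB}$. Take $N=mB$ and $\K=(\K'')^m$.
\end{proof}

\section{Applications to the Markoff-Lagrange spectrum}\label{section4}
We allow an arbitrary sequence of targets $y=(y_n)_{n\ge0}$. Let $E_y(t)$ be the set of $\alpha>1$ for which some $\xi\ne0$ satisfies
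$\limsup_{n\to\infty}\|\xi\alpha^n-y_n\|\le t$. The set $E(t)$ of the introduction corresponds to $y=0$.

\begin{theorem}\label{thm:bases}
Let $0<t<1/2$ and $1<\beta'<\beta$.\\
(1) We have
\[
\dim_H\bigl(E_y(t)\cap(1,\beta]\bigr)\le\max\Bigl\{0,\ 2+\frac{\log2t}{\log\beta}\Bigr\}.
\]
(2) If $t>(\beta-1)^{-2}$, then
\[
\dim_H\bigl(E_y(t)\cap[\beta',\beta]\bigr)=\min\Bigl\{1,\ 2+\frac{\log2t}{\log\beta}\Bigr\}.
\]
\end{theorem}

Measuring the bottom of the spectrum by a power of the base gives an analogue of Jarn\'ik's theorem.

\begin{cor}\label{cor:jarnik}
For $1\le w\le2$, the set of $\alpha>1$ for which some $\xi\ne0$ satisfies
\[
\limsup_{n\to\infty}\|\xi\alpha^n\|\le\frac1{2\alpha^w}
\]
has Hausdorff dimension $2-w$. So does its intersection with any proper interval on which $\alpha^{-w}>2(\alpha-1)^{-2}$.
\end{cor}

Indeed, on a short interval $[\beta',\beta]$ this set lies between $E(\beta^{-w}/2)$ and $E(\beta'^{-w}/2)$.
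Taking $y_n=t=1/4$ in Theorem \ref{thm:bases} gives the next statement.

\begin{cor}\label{cor:Z}
The bases $\alpha\in(1,\beta]$ which have a $Z$-number form a set of Hausdorff dimension at most $\max\{0,2-\log2/\log\beta\}$.
\end{cor}

We also obtain a formula for a fixed base and polynomial coefficients, the setting of the spectra $\LL^{(k)}$ in \cite{AKK}.
By Lemma \ref{lem:sep} it applies to all bases outside a set of dimension zero.

\begin{theorem}\label{thm:fixed}
Let $\alpha$ be separated, $k\ge0$ and $0<t<1/2$. The set of $A\in\R[X]$ with $\deg A\le k$ and
$\limsup_{n\to\infty}\|A(n)\alpha^n-y_n\|\le t$ has Hausdorff dimension at most
\[
\max\Bigl\{0,\ k+1+\frac{\log2t}{\log\alpha}\Bigr\}.
\]
Equality holds if $t>(\alpha-1)^{-k-1}$.
\end{theorem}

\begin{rem}
The bottom of the spectrum also settles the closedness question in the third problem of \cite{AKK}, in the negative.
If $|\xi\alpha^n-u_n|<1/(2\alpha+2)$ for integers $u_n$ and all large $n$, then $u_{n+1}$ is eventually the integer nearest to $\alpha u_n$.
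So $\LL(\alpha)\cap[0,1/(2\alpha+2))$ is countable for every $\alpha$. For a Salem number, $\LL(\alpha)$ is dense in $[0,1/2]$ by
\cite[Theorem 3]{AKK}. Hence it is not closed.
\end{rem}

\section{Proof of the theorems in Section \ref{section4}}\label{section5}
\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Let $d=k+1$, and identify $A$ with the element $v=(A(n)\alpha^n)$ of $V$. Fix $t<t_1<1/2$ and $\kappa>\max\{1,2t_1\alpha^d\}$.
For each $v$ in the set there are $n_0$ and $u_n\in y_n+\Z$ with $|v_n-u_n|\le t_1$ for $n\ge n_0$.
It is enough to fix $n_0$, and a unit cube containing $(v_{n_0},\dots,v_{n_0+d-1})$. Subtract an element of $V$ to move the cube to the origin.
By Theorem \ref{thm:count}(1), at most $\kappa^N$ vectors $(u_{n_0+j})_{j<N+d}$ occur. By \eqref{eq:box}, each confines $v$ to a set of diameter
$O(N^d\alpha^{-N})$. So the dimension is at most $\log\kappa/\log\alpha$, which gives the upper bound.

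Now let $t>(\alpha-1)^{-d}$ and $1<\kappa<2t\alpha^d$, and take $N$ and $\K$ from Theorem \ref{thm:count}(2).
Start from $u_j=y_j$ for $j<d$, and extend $u$ by $N$ terms at a time, with $u_n\in y_n+\Z$. At each stage, the possible new blocks of $\A u$ form a coset of
$\Gamma_N$. Keep $\lceil\kappa^N\rceil$ extensions whose block lies in $\K$. For every infinite branch of this tree, $x=\B\A u$ satisfies $|x_n|\le t$, and
$v=u-x$ belongs to $V$. If two branches differ within $m$ stages, then $|v_j-\tilde v_j|\ge1-2t$ for some $j<mN+d$, so
$|v-\tilde v|\gg m^{-d}\alpha^{-mN}$. The mass distribution principle, applied to the uniform measure on the tree, gives dimension at least
$\log\kappa/\log\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bases}]
We take $d=2$ unless otherwise stated, and show the base as a subscript. Note that
\begin{equation}\label{eq:geom}
\A_\alpha\bigl((ur^j)_j\bigr)=\bigl(ur^j(r-\alpha)^2\bigr)_j .
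\end{equation}

We prove (1). We may consider only $\xi>0$, since $y$ can be replaced by $-y$. By Lemma \ref{lem:sep} and a countable covering, it suffices to bound the dimension
in small neighbourhoods $J$ of a separated $\alpha_0\le\beta$. Fix $t<t_1<t_2<1/2$ and $\kappa>\max\{1,2t_2\alpha_0^2\}$, and take $N$ from
Theorem \ref{thm:count}(1) for $\alpha_0$ and $t_2$.

Let $\alpha\in J$, and suppose that $|\xi\alpha^n-u_n|\le t_1$ for all large $n$, with $u_n\in y_n+\Z$. Put $r=u_{n+1}/u_n$, so that $r-\alpha=O(1/u_n)$.
The sequence $z_j=\xi\alpha^{n+j}-u_nr^j$ has $|z_0|,|z_1|\le t_1$. By \eqref{eq:geom}, $(\A_\alpha z)_j=O_N(1/u_n)$ for $j<N$.
If $J$ is small and $u_n$ is large, then for $j<N+2$ the sequence $z$ stays within $t_2-t_1$ of the element of $V_{\alpha_0}$ with the same first two terms.
So $(u_{n+j}-u_nr^j)_{j<N+2}$ is one of the vectors counted in Theorem \ref{thm:count}(1). Thus, given $(u_n,u_{n+1})$, there are at most $\kappa^N$
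possibilities for $(u_{n+N},u_{n+N+1})$.

There are countably many choices of a starting index and a starting pair. From each of them we reach at most $\kappa^{mN}$ pairs after $m$ steps. Each pair confines
$\alpha$ to an interval of length $O((\inf J)^{-mN})$. Hence
\[
\dim_H(E_y(t)\cap J)\le\log\kappa/\log\inf J .
\]
As $2+\log2t/\log\alpha$ increases with $\alpha$, this proves (1).

We prove the lower bound in (2). Choose a separated $\alpha_0\in(\beta',\beta)$ and $t'<t$ with $t'>(\alpha_0-1)^{-2}$. Let $1<\kappa<2t'\alpha_0^2$, and take $N$ and a
$t'$-admissible set $\K$ from Theorem \ref{thm:count}(2) for $\alpha_0$. Choose $u_0\in y_0+\Z$ very large, and $u_1\in y_1+\Z$ with $|u_1-\alpha_0u_0|\le1$.

Suppose that $u_0,\dots,u_{n+1}$ have been chosen, where $N$ divides $n$. Put $r_n=u_{n+1}/u_n$ and $z_j=u_{n+j}-u_nr_n^j$, so that $z_0=z_1=0$.
As the terms $u_{n+j}\in y_{n+j}+\Z$ $(2\le j\le N+1)$ vary, the vector $((\A_{\alpha_0}z)_j)_{j<N}$ runs through a coset of $\Gamma_N$.
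Keep $\lceil\kappa^N\rceil$ extensions for which it lies in $\K$. This defines a tree.

Along any branch we have $z_j=O_N(1)$, and hence $u_{n+j+1}/u_{n+j}=r_n+O_N(1/u_n)$ for $j\le N$. By induction, $u_n$ grows geometrically and the ratios converge to
a number $\alpha$ with
\[
\alpha-\alpha_0=O_N(1/u_0),\qquad u_{j+1}-\alpha u_j=O_N(1).
\]
By \eqref{eq:geom}, the sequence $\A_\alpha u$ is uniformly within $O_N(1/u_0)$ of a concatenation of elements of $\K$. Therefore
$x=\B_\alpha\A_\alpha u$ satisfies $|x_j|\le t'+O_N(1/u_0)\le t$. We have $u_j-x_j=(\xi+\xi'j)\alpha^j$ for some $\xi$ and $\xi'$. Here $\xi'=0$, because
$u_{j+1}-\alpha u_j$ is bounded, and $\xi=u_0-x_0>0$. Thus $\alpha\in E_y(t)\cap[\beta',\beta]$.

Let $\mu$ be the image of the uniform measure on the tree under the map from a branch to $\alpha$. It remains to see that not too many branches give
nearly the same base. Fix $t<t_1<t_2<1/2$ and $\kappa_1>\max\{1,2t_2\alpha_0\}$, and take $N_1$ from Theorem \ref{thm:count}(1) for $d=1$, $\alpha_0$ and $t_2$.
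Let $\tilde\alpha$ be sufficiently close to $\alpha_0$, and suppose that $|u_j-\xi\tilde\alpha^j|\le t_1$ for $n\le j\le n+N_1$. Then
$(u_{n+j}-u_n\tilde\alpha^j)_{j\le N_1}$ is within $t_2$ of $((\xi\tilde\alpha^n-u_n)\alpha_0^j)_j$, so $u_n$ has at most $\kappa_1^{N_1}$ such continuations.
Consequently, for fixed $u_0$ and $\tilde\alpha$, only $O(\kappa_1^n)$ sequences $(u_j)_{j\le n+1}$ stay within $t_1$ of some $(\xi\tilde\alpha^j)_j$.
By taking $u_0$ large, we ensure that this applies to every $\tilde\alpha$ in the support of $\mu$.

Let $\alpha_+$ be the largest point of this support, and let $I$ be an interval of length $m^{-2}\alpha_+^{-mN}$ which contains a point $\tilde\alpha$ of it.
If $m$ is large, every branch with $\alpha\in I$ satisfies $|u_j-\xi\tilde\alpha^j|\le t_1$ for $j\le mN+1$. Hence
$\mu(I)\ll(\kappa_1/\kappa)^{mN}$, and the mass distribution principle gives
\[
\dim_H\bigl(E_y(t)\cap[\beta',\beta]\bigr)\ge\frac{\log(\kappa/\kappa_1)}{\log\alpha_+}.
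\]
We can take $\alpha_0$ and $\alpha_+$ arbitrarily close to $\beta$, $\kappa$ close to $2t\beta^2$, and $\kappa_1$ close to $\max\{1,2t\beta\}$.
The right side then tends to $\min\{1,2+\log2t/\log\beta\}$.
\end{proof}

\section{Open problems}\label{section6}
The following questions remain.
\begin{enumerate}
\item Does equality hold in \eqref{eq:main} for all $t$? The hypothesis $t>(\beta-1)^{-2}$ serves only to provide the weight $F_0$, which guarantees that
every branch continues and splits. A positive answer would make $3/2$ a limit of bases with $Z$-numbers, of local dimension $2-\log2/\log(3/2)$.
\item Does Theorem \ref{thm:fixed} hold for every transcendental $\alpha$? Separation enters only through Proposition \ref{prop:erg}. For self-similar
measures on the line, the corresponding hypothesis has recently been removed in \cite{KK,OAI}.
\item Does $\LL(\alpha)$ contain $[1/(2\alpha),1/2]$ for every transcendental $\alpha$?
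\item For fixed $t$, what is the dimension of the set of $\alpha$ with $t\in\LL(\alpha)$? Theorem \ref{thm:bases} gives an upper bound.
\end{enumerate}

\end{document}
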